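\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{openproblem}[theorem]{Open Problem}
\newtheorem*{theorem*}{Theorem}

\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\operatorname{ML}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}

\title{Linear Hashing is Slightly More Awesome}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that $h(x)=((ax+b)\bmod p)\bmod m$, with random $a$ and $b$, places $n$ keys in $m=\Theta(n)$ buckets. The worst-case expected maximum load is known to lie between $n^{\Omega(1/\log\log n)}$ and $\tilde O(n^{1/3})$. We break the cube-root bound. For every key set, the exponent is below $1/3$ once $p\ge n^{3+\eps}$, and it tends to $2/7$ as $\log p/\log n$ grows. It is also below $1/3$ for $p\le n^{5/3-\eps}$. We obtain $n^{2/7+o(1)}$ for a randomly chosen prime, for multiply-shift hashing with $\log_2 n$ spare bits, and for real multipliers. The last result improves a bound of Konyagin, Ruzsa and Schlag from 2000.

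We also show that, for universes of polynomial size, the lower bound cannot be raised to a power of $n$ unless Montgomery's large values conjecture, or its analogue for Dirichlet characters, is false.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a number of buckets $m<p$. \emph{Linear hashing}, the universal family of Carter and Wegman~\cite{CW}, sends a key $x\in\F_p$ to
\[
 h_{a,b}(x)=((ax+b)\bmod p)\bmod m,
\]
with $a,b\in\F_p$ independent and uniform. We study the expected size of the fullest bucket for the worst set of $n$ keys, when $m=\Theta(n)$.

Counting collisions bounds this \emph{maximum load} by $O(\sqrt n)$, and Knudsen~\cite{Knu} proved the bound $O((n\log n)^{1/3})$. Recently Zamir~\cite{Zam}, and independently Bakshi, Conway, Koml\'os, Kuszmaul and Westover~\cite{BCKKW}, found key sets of super-polylogarithmic load. The main theorem of~\cite{Zam} is the lower bound
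\begin{equation}\label{eq:lower}
 \exp\left(\Big(\frac{\log2}{3}-o(1)\Big)\frac{\log n}{\log\log n}\right).
\end{equation}
The exponent $1/3$ predates Knudsen's work. In answer to a question of Koml\'os and Ruzsa, Konyagin, Ruzsa and Schlag~\cite{KRS} showed that every set of $n$ integers has a real dilate with at most $n^{1/3+o(1)}$ points in each arc of length $1/n$ modulo one. To our knowledge, the exponent has not been lowered in either model. We lower it in both.

\begin{theorem*}[Main upper bound, informal]
For every set of $n$ keys in $\F_p$, the expected maximum load of linear hashing is at most
\[
 n^{\frac27+\frac{1}{21(\gamma-2)}+o(1)}\quad\text{if }p\ge n^\gamma,\ \gamma\ge3,
 \qquad\text{and}\qquad
 O(p^{1/5}\log n)\quad\text{if }p\le n^2 .
\]
\end{theorem*}

For integer keys smaller than $u$, we deduce the bound $n^{2/7+o(1)}$ in each of the following settings:
\begin{itemize}
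\item real multipliers, as in~\cite{KRS};
\item linear hashing with a random prime from $[P,2P]$, for any $P>\max\{u,m\}$;
\item linear hashing with any fixed prime $p\ge nu$;
\item the multiply-shift family of~\cite{DHKP} with modulus $2^w\ge nu$.
\end{itemize}

Two things are not proved here. For a fixed prime between $n^{5/3}$ and $n^3$, with keys ranging over all of $\F_p$, we do not improve Knudsen's bound. We also do not raise the lower bound~\eqref{eq:lower}. What we prove on that side is an obstacle to raising it substantially.

\subsection{Connection to Dirichlet polynomials}

Zamir asks whether the maximum load is a power of $n$. He observes that the arithmetic Kakeya conjecture need not forbid this, because a heavy bucket may be a very sparse subset of a progression. We show that Montgomery's large values conjecture does forbid it in the usual range of parameters. For keys smaller than $u$, that conjecture gives load $u^{o(1)}$ for real multipliers and for all moduli at least $nu$. Its analogue for Dirichlet characters gives load $p^{o(1)}$ for every prime and every key set. Under the latter hypothesis, \eqref{eq:lower} has the correct polynomial exponent, namely zero, whenever $p\le n^{O(1)}$.

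\subsection{Earlier ideas used in the proofs}

Lemma~\ref{lem:amplify} is a refinement of Knudsen's main lemma~\cite{Knu}. The Cauchy--Schwarz step in Lemma~\ref{lem:sumset} is close to one that Chen and Korsky~\cite{CK} use for unions of complete progressions. Their argument needs the midpoints of a progression, which a sparse subset may lack. Our procedure for extracting common divisors is a simple relative of the one used by Koukoulopoulos and Maynard~\cite{KM}. Real and modular hashing were previously compared in~\cite{BCKKW}. Section~\ref{sec:barrier} adapts the construction by which Bourgain~\cite{Bou91,Bou93} related Montgomery's conjecture to Kakeya sets.

The new ingredients are the removal of structured keys in Lemma~\ref{lem:prune} and the incidence bound in Lemma~\ref{lem:walks}.

\paragraph{Organization.}
Section~\ref{sec:overview} sketches the argument. Section~\ref{sec:reduction} reduces the problem to the neighborhood of one key, and Section~\ref{sec:upper} proves the main bound. Section~\ref{sec:real} treats the other hashing models. Section~\ref{sec:barrier} contains the conditional results, and Section~\ref{sec:discussion} lists what remains open.

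\section{Overview}\label{sec:overview}

After a change of multiplier, each bucket is an interval of about $p/n$ residues. Suppose that a typical multiplier puts $K$ keys in one such interval. Knudsen's argument turns this into roughly $K^2$ pairs of keys at the much smaller distance $p/(nK)$. Only about $n/K$ pairs are expected to be so close, and so $K^3\lesssim n$.

At a small cost, the same argument produces close pairs that lie in \emph{groups} of $n^{\Omega(\eps)}$ keys. We show that, for large $p$ and after some keys are discarded, only about a $K^{-1/2}$ fraction of all close pairs lie in such groups. This gives $K^{7/2}\lesssim n$.

Fix a key $x$. Outside negligible events, much of a group around $x$ lies in a progression $\{x+jd:|j|\le H\}$. For this progression to land near $x$ is $H$ times less likely than for a single key to do so. The fraction we need is therefore about $I_H/(nH)$, where $I_H$ counts incidences between keys and such progressions through $x$. We bound $I_H$ in two ways.

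For small $H$, each incidence expresses $x$ as one of $O(H^2)$ affine combinations of two other keys. Keys with many such expressions lie in the popular part of a sum of two dilates of the key set, and such sets hash well. After discarding these keys we have $I_H\lesssim H^2n/K$.

For large $H$, we show that $I_H\lesssim n$. Otherwise we could walk from key to progression to key with many choices at each step. The denominators along such a walk hardly cancel, so the walks would have more than $n$ different endpoints. This step needs $p$ to be large.

Together, the two bounds give a fraction of at most $\min\{H/K,1/H\}\le K^{-1/2}$.

\section{From Maximum Load to a Single Key}\label{sec:reduction}

\subsection{The hashing model}

Throughout, $n$ is sufficiently large and $m=\Theta(n)$. Implied constants may depend on the constants in this relation and on parameters declared fixed. The prime $p$ satisfies $p\ge n$ and $p>m$, and $X\subseteq\F_p$ has $n$ elements. We write $\ML(h,X)$ for the largest number of keys of $X$ with the same value of $h$.

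For $z\in\F_p$, let $\|z\|$ be the least absolute value of an integer representing $z$. An \emph{interval} is a set of consecutive residues. Put $L=\lceil p/n\rceil\le 2p/n$. For $f:\F_p\to[0,\infty)$ define
\[
 M_\theta(f)=\max_{I}\sum_{x:\ \theta x\in I}f(x),
\]
where $I$ ranges over intervals of $L$ elements. This is monotone, homogeneous and subadditive in $f$. We identify sets with their indicator functions.

Unless stated otherwise, probabilities and expectations refer to a uniform $\theta\in\F_p^*$. For $z\ne0$ and real $W\ge0$,
\begin{equation}\label{eq:close}
 \Pr[\|\theta z\|\le W]\le \frac{2W}{p-1}\le\frac{4W}{p}.
\end{equation}
We also use the divisor bound: the number $\tau(v)$ of positive divisors of $v$ is $n^{o(1)}$ for $1\le v\le n^{O(1)}$.

\begin{lemma}[\cite{Knu,Zam}]\label{lem:model}
$\E_{a,b}[\ML(h_{a,b},X)]=O(\E M_\theta(X))$.
\end{lemma}

\begin{proof}
The multiplier $a=0$ contributes $n/p\le1$. Let $a\neq0$. Each key in bucket $r$ satisfies $ax+b=r+mj$ in $\F_p$ for some $0\le j<\lceil p/m\rceil$. So $\theta=am^{-1}$ maps the bucket into $O(1)$ intervals of $L$ elements.
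\end{proof}

\subsection{Discarding structured keys}

\begin{lemma}[Sumsets hash well]\label{lem:sumset}
Let $\alpha,\beta\in\F_p^*$, and let $r(z)$ count the pairs $(y,y')\in X^2$ with $\alpha y+\beta y'=z$. Then $\E M_\theta(r)\le36n$.
\end{lemma}

\begin{proof}
Partition $\F_p$ into intervals $I_i$ of $L$ elements, with possibly one shorter interval. Let $A_i$ and $B_i$ count the keys $y$ with $\theta\alpha y\in I_i$ and $\theta\beta y\in I_i$, respectively.

Fix an interval $I$ of $L$ elements. For each $i$, the set $I_i+I_{i'}$ meets $I$ for at most four indices $i'$, and symmetrically. Since $A_iB_{i'}\le(A_i^2+B_{i'}^2)/2$, we get
\[
 M_\theta(r)\le2\sum_i(A_i^2+B_i^2).
\]
By~\eqref{eq:close}, $\E\sum_iA_i^2\le n+4n^2L/p\le9n$. The same holds for the $B_i$.
\end{proof}

For $x\in\F_p$ and an integer $1\le H<p/2$, define
\[
 T_H(x)=\big|\{(d,i,j):\ d\in\F_p^*,\ \ 0<|i|,|j|\le H,\ \ i\ne j,\ \ x+id\in X,\ \ x+jd\in X\}\big|.
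\]

\begin{lemma}[Pruning]\label{lem:prune}
For every $K_0\ge1$ there is a set $Z\subseteq X$ such that
\begin{enumerate}
\item[(i)] $\E M_\theta(X\setminus Z)=O(K_0\log n)$;
\item[(ii)] $T_H(x)\le H^2n/K_0$ for all $x\in Z$ and all powers of two $H$ with $H\le n^2$ and $H<p/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y=x+id$ and $y'=x+jd$, then $x=\frac{j}{j-i}\,y-\frac{i}{j-i}\,y'$, and both coefficients are nonzero in $\F_p$. Hence $T_H$ is bounded by a sum of at most $4H^2$ functions of the type in Lemma~\ref{lem:sumset}. This gives $\E M_\theta(T_H)\le144H^2n$.

Let $Z$ consist of all keys that satisfy (ii). Then, pointwise,
\[
 \one_{X\setminus Z}\le\sum_H\frac{K_0}{H^2n}\,T_H,
\]
where the sum has $O(\log n)$ terms. Applying $\E M_\theta$ proves (i).
\end{proof}

\subsection{Amplification}

Knudsen shows that a heavy bucket forces many very close pairs. We need these pairs to occur in groups.

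\begin{lemma}[Amplification]\label{lem:amplify}
Let $Z\subseteq X$, and let $k,K$ be integers with $k\ge2$ and $8k\le K\le n$. Put
\[
 W=\frac{32kp}{nK},\qquad
 N_\theta(x)=\big|\{y\in X\setminus\{x\}:\ \|\theta(y-x)\|\le W\}\big|.
\]
Then
\[
 K^2\Pr[M_\theta(Z)\ge K]\le O(\log n)\sum_{x\in Z}\E\big[N_\theta(x)\,\one\{N_\theta(x)\ge k\}\big].
\]
\end{lemma}

\begin{proof}
Let $S=\lfloor K/(8k)\rfloor$. Then $S\ge K/(16k)$, so $L/S\le W$. Also $4SL\le p/k<p$.

Let $\Theta$ be the set of $\theta\in\F_p^*$ with $M_\theta(Z)\ge K$. For each $\theta\in\Theta$, choose a set $C_\theta\subseteq Z$ of $K$ keys and a residue $t_\theta$ such that
\[
 \theta x=t_\theta+j_\theta(x),\qquad 0\le j_\theta(x)<L\qquad(x\in C_\theta).
\]
Fix $\phi\in\F_p^*$, and let $P$ be the set of primes $s\in(S,2S]$ with $s\phi\in\Theta$. For $s\in P$, partition $C_{s\phi}$ into at most $2S$ \emph{$s$-cells} according to $j_{s\phi}(x)\bmod s$. The cells have two properties.

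First, two keys $x,y$ in one cell satisfy $\|\phi(x-y)\|\le L/S\le W$. Thus $N^+(x):=N_\phi(x)+1$ is at least the size of every cell containing $x$.

Second, for distinct $s,s'\in P$, the set $C_{s\phi}\cap C_{s'\phi}$ lies in a single $s$-cell. Indeed, take $x,y$ in this set, and put $j=j_{s\phi}(x)-j_{s\phi}(y)$ and $j'=j_{s'\phi}(x)-j_{s'\phi}(y)$. Then $s'j\equiv sj'\pmod p$ and $|s'j-sj'|<4SL<p$. So $s'j=sj'$, and $s$ divides $j$.

Let $U_s$ be the union of the $s$-cells with at least $2k$ keys. The other cells hold at most $4Sk\le K/2$ keys, so $|U_s|\ge K/2$. Let $U=\bigcup_sU_s$, and let $\mu(x)$ count the sets $U_s$ containing $x$. The two properties give
\[
 \sum_{x\in U}\frac{\mu(x)^2}{N^+(x)}
 =\sum_{s,s'\in P}\ \sum_{x\in U_s\cap U_{s'}}\frac1{N^+(x)}
 \le2S|P|+|P|^2\le3S|P|.
\]
Since $\sum_x\mu(x)\ge|P|K/2$, Cauchy--Schwarz yields
\[
 \sum_{x\in U}N^+(x)\ge\frac{|P|K^2}{12S}.
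\]
Every $x\in U$ lies in $Z$ and has $N_\phi(x)\ge k$ and $N_\phi(x)\ge N^+(x)/2$. Now average over $\phi$. Chebyshev's estimate for primes gives $\E_\phi|P|=\Omega(S/\log n)\cdot\Pr[\theta\in\Theta]$, and the lemma follows.
\end{proof}

\section{Upper Bound for Linear Hashing}\label{sec:upper}

\subsection{Small primes}

For small primes, pruning and amplification already suffice.

\begin{theorem}\label{thm:small}
If $p\le n^2$, then $\E_{a,b}[\ML(h_{a,b},X)]=O(p^{1/5}\log n)$.
\end{theorem}

\begin{proof}
Take $Z$ from Lemma~\ref{lem:prune} with $K_0=p^{1/5}$. Since $M_\theta(Z)\le L$, it suffices to consider $K_0\le K\le\min\{L,n\}$. Apply Lemma~\ref{lem:amplify} with $k=2$, so that $32\le W\le4p/n$. Let $H$ be the power of two in $[W,2W)$. Substituting $d=\theta^{-1}$, we find for $x\in Z$ that
\[
 \E\big[N_\theta(x)(N_\theta(x)-1)\big]\le\frac{T_H(x)}{p-1}
 =O\Big(\frac{W^2n}{K_0\,p}\Big)=O\Big(\frac{p}{nK^2K_0}\Big).
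\]
Hence $\Pr[M_\theta(Z)\ge K]=O(p\log n/(K_0K^4))$. Summing over $K$ gives
\[
 \E M_\theta(Z)\le K_0+O(p\log n/K_0^4)=O(p^{1/5}\log n).
\]
Lemmas~\ref{lem:prune}(i) and~\ref{lem:model} finish the proof.
\end{proof}

\subsection{Counting spread progressions}

Fix $0<\eps<1/20$ and a set $Y\subseteq\F_p^*$ with $|Y|\le n$. In the application, $Y$ consists of the differences between one key and all the others.

\begin{definition}
A finite set $A$ of nonzero integers is \emph{spread} if no integer $g>n^\eps$ divides more than $n^{-\eps^2}|A|$ of its elements.

For $1\le H<p/2$ and $d\in\F_p^*$, let $A_H(d)$ be a largest spread set $A\subseteq[-H,H]$ with $|A|\ge2$ and $dA\subseteq Y$. If there is no such set, let $A_H(d)=\emptyset$. Put
\[
 I_H=\sum_{d\in\F_p^*}|A_H(d)|.
\]
\end{definition}

We will use the following standard lattice point count twice.

\begin{lemma}\label{lem:lattice}
Let $\lambda\in\F_p$ and $R>0$. The points $(i,j)\in\Z^2\cap[-R,R]^2$ with $j\equiv\lambda i\pmod p$ either lie on one line through the origin or number at most $24R^2/p$.
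\end{lemma}

\begin{proof}
The congruence defines a lattice of determinant $p$. If the points are not collinear, their convex hull has area $\Delta\in[p/2,4R^2]$. By Pick's theorem there are at most $2\Delta/p+2\le6\Delta/p$ of them.
\end{proof}

\begin{lemma}[Incidence bound]\label{lem:walks}
Fix an integer $\ell\ge1$. If $H\le n^2$ and $H<p/2$, then
\[
 I_H\le n^{1+2\eps}\Big(n^{1/\ell}+H^2(n/p)^{1/\ell}\Big).
\]
\end{lemma}

\begin{proof}
Assume $I_H>0$ and put $r=I_H/(2n)$. Form a bipartite graph between $Y$ and $\F_p^*$ by joining $y$ to $d$, with \emph{label} $a$, whenever $y=ad$ and $a\in A_H(d)$. It has $I_H$ edges, and the edges at any vertex have distinct labels.

\emph{A dense subgraph.} Repeatedly delete a vertex $y$ of degree less than $r$, or a vertex $d$ of degree less than $|A_H(d)|/2$. Deletions of the first kind remove fewer than $rn$ edges in total. When a vertex $d$ is deleted, it has fewer edges than it has already lost. So fewer than $2rn=I_H$ edges are removed altogether, and some edge survives. We work in the surviving graph.

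Let $\tau^*=\max_{v\le H^\ell}\tau(v)=n^{o(1)}$. For any $1\le v\le H^\ell$, spreadness shows that at most $\tau^*n^{-\eps^2}|A_H(d)|<|A_H(d)|/2$ elements $a\in A_H(d)$ have $\gcd(a,v)>n^\eps$. Therefore:
\begin{equation}\label{eq:coprime}
 \text{every non-isolated surviving $d$ has an edge whose label $a$ satisfies }\gcd(a,v)\le n^\eps.
\end{equation}

\emph{Walks.} Fix a surviving vertex $y_0\in Y$ and put $w_0=v_0=1$. For $i=1,\dots,\ell$, do the following.
\begin{itemize}
\item Choose any edge at $y_{i-1}$. Call its label $b_i$ and its other endpoint $d_i$.
\item Leave $d_i$ by the edge with the smallest label $a_i$ such that $\gcd(a_i,v_{i-1}b_i)\le n^\eps$. It exists by~\eqref{eq:coprime}. Call its other endpoint $y_i$.
\item Write the rational number $\prod_{j\le i}a_j/b_j$ in lowest terms as $w_i/v_i$, with $v_i>0$.
\end{itemize}
Then $|w_i|,v_i\le H^i$ and $y_i=y_0w_iv_i^{-1}$ in $\F_p$. There are at least $r^\ell$ walks, and each is determined by $(b_1,\dots,b_\ell)$.

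\emph{Few walks give the same fraction.} Put $e_i=\gcd(w_{i-1},b_i)$. The reduced denominator of $w_{i-1}/(v_{i-1}b_i)$ is $v_{i-1}|b_i|/e_i$. Multiplying by $a_i$ cancels a factor $g_i\le n^\eps$ from it. Thus
\begin{equation}\label{eq:denominators}
 v_ig_i=v_{i-1}\cdot\frac{|b_i|}{e_i}\le H^\ell .
\end{equation}
Suppose that $v_\ell$ is given. We first work backwards. Once $v_i$ is known, there are at most $n^\eps$ choices for $g_i$, and then at most $\tau^*$ choices for the divisor $v_{i-1}$ of $v_ig_i$.

We next work forwards. Once $b_1,\dots,b_{i-1}$ are known, so is $w_{i-1}$. There are at most $\tau^*$ choices for its divisor $e_i$, and then~\eqref{eq:denominators} determines $b_i$ up to sign. Hence each fraction $w_\ell/v_\ell$ arises from at most $(2n^\eps{\tau^*}^2)^\ell$ walks.

\emph{Few fractions give the same endpoint.} Given $y_\ell$, the vector $(v_\ell,w_\ell)$ is primitive, has positive first coordinate, and satisfies $w_\ell\equiv(y_\ell/y_0)v_\ell\pmod p$. By Lemma~\ref{lem:lattice} there are at most $1+24H^{2\ell}/p$ such vectors in $[-H^\ell,H^\ell]^2$.

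There are at most $n$ endpoints, so
\[
 r^\ell\le(2n^\eps{\tau^*}^2)^\ell\cdot n\cdot(1+24H^{2\ell}/p).
\]
Take $\ell$-th roots and use $I_H=2nr$.
\end{proof}

\subsection{The neighbors of one key}

We now show that a large group of neighbors almost always contains a spread progression.

\begin{lemma}\label{lem:local}
Let $0<W<p/2$ and $\rho=nW/p$. Let $k\ge4n^{3\eps}$, and let $H_1$ be a power of two with $H_1\le n^2$ and $H_1<p/2$. Put $N=|\{y\in Y:\|\theta y\|\le W\}|$. Then
\[
 \E\big[N\one\{N\ge k\}\big]
 =O\Bigg(\rho^2+\frac{\rho n}{H_1}+n^{3\eps}\rho\sum_{H\le H_1}\frac{I_H}{nH}\Bigg),
\]
where $H$ runs over powers of two.
\end{lemma}

\begin{proof}
Let $J$ be the set of integers in $[-W,W]$ that represent elements of $\theta Y$. Then $|J|=N$ and $0\notin J$. We first remove two exceptional events.

\emph{Many far pairs.} Call $(i,j)\in J^2$ \emph{far} if $\max\{|i|,|j|\}>H_1\gcd(i,j)$, and let $F$ count the far pairs. Fix $y,y'\in Y$. Each $\theta$ for which $(\theta y,\theta y')$ is represented by a far pair gives a different point of the set in Lemma~\ref{lem:lattice}, with $\lambda=y'/y$ and $R=W$.

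If that set lies on a line, its points are multiples of one primitive vector. They can be far only if this vector has a coordinate larger than $H_1$ in absolute value, and then there are at most $2W/H_1$ nonzero points. Consequently
\[
 \E F\le\frac{n^2}{p-1}\Big(\frac{24W^2}{p}+\frac{2W}{H_1}\Big)
 =O\Big(\rho^2+\frac{\rho n}{H_1}\Big).
\]
On the event $F>N^2/2$ we have $N\le2F$, so this event contributes an acceptable amount.

\emph{Many small divisors.} Let $\tau_1(j)$ count the positive divisors of $j$ that are at most $H_1$. For $t=\lceil3/\eps\rceil$,
\[
 \sum_{1\le j\le W}\tau_1(j)^t
 \le\sum_{c_1,\dots,c_t\le H_1}\frac{W}{\operatorname{lcm}(c_1,\dots,c_t)}
 \le W\sum_{v\le H_1^t}\frac{\tau(v)^t}{v}\le Wn^{o(1)}.
\]
So at most $W/n^2$ positive integers $j\le W$ have $\tau_1(j)>n^\eps$. The probability that $J$ contains such an integer or its negative is $O(\rho/n^2)$. Since $N\le n$, this event contributes $O(\rho/n)=O(\rho n/H_1)$.

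\emph{The remaining case.} Suppose that $N\ge k$ and that neither event occurs. Some $j_0\in J$ forms a pair that is not far with at least $N/2$ elements $j\in J$. For each such $j$, the integer $|j_0|/\gcd(j_0,j)$ is a divisor of $j_0$ and is at most $H_1$. So the gcd takes at most $n^\eps$ values. Choosing the most popular value $g$, we obtain
\[
 gA\subseteq J,\qquad A\subseteq[-H_1,H_1]\setminus\{0\},\qquad |A|\ge N/(2n^\eps).
\]
While $A$ is not spread, take $g'>n^\eps$ that divides more than $n^{-\eps^2}|A|$ of its elements. Keep only those elements, divide them by $g'$, and replace $g$ by $gg'$. As $H_1\le n^2$, this stops within $2/\eps$ steps. We end with $gA\subseteq J$, where $A$ is spread and $|A|\ge N/(2n^{3\eps})\ge2$.

Let $H\le H_1$ be the least power of two with $A\subseteq[-H,H]$, and put $d=g\theta^{-1}$. Then $dA\subseteq Y$ and $\|\theta d\|\le g\le2W/H$. Therefore
\[
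 N\le2n^{3\eps}\sum_{H\le H_1}\ \sum_{d\in\F_p^*}|A_H(d)|\cdot\one\{\|\theta d\|\le2W/H\}.
\]
The sets $A_H(d)$ do not depend on $\theta$. By~\eqref{eq:close}, the right side has expectation at most $16n^{3\eps}\rho\sum_HI_H/(nH)$.
\end{proof}

\subsection{Hashing upper bound}

\begin{theorem}[Upper bound for linear hashing]\label{thm:main}
Fix $\gamma\ge3$, and put $\kappa=\frac27+\frac1{21(\gamma-2)}$. For every prime $p\ge n^\gamma$ and every $X\subseteq\F_p$ of size $n$, both $\E M_\theta(X)$ and $\E_{a,b}[\ML(h_{a,b},X)]$ are at most $n^{\kappa+o(1)}$. The $o(1)$ term does not depend on $p$ or $X$.
\end{theorem}

\begin{proof}
Put
\[
 \sigma=1-3\kappa=\frac{\gamma-3}{7(\gamma-2)}\in\Big[0,\frac17\Big),
 \qquad
 t_0=\kappa-2\sigma=\frac1{3(\gamma-2)}.
\]
Let $H_1$ be the largest power of two not exceeding $n^{1+\sigma}$. Take $Z$ from Lemma~\ref{lem:prune} with $K_0=n^\kappa$. Fix $x\in Z$ and let $Y=(X-x)\setminus\{0\}$. We claim that
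\begin{equation}\label{eq:saving}
 \frac{I_H}{nH}\le2n^{2\eps-\sigma}\qquad\text{for all powers of two }H\le H_1.
\end{equation}

Suppose first that $H\le n^{\kappa-\sigma}$. No set $A_H(d)$ is a singleton, so
\[
 I_H\le\sum_d|A_H(d)|\big(|A_H(d)|-1\big)\le T_H(x)\le H^2n^{1-\kappa}\le Hn^{1-\sigma}.
\]

Otherwise $H=n^{t+\sigma}$ for some $t\in[t_0,1]$. Apply Lemma~\ref{lem:walks} with $\ell=\lceil1/t\rceil$, which is bounded in terms of $\gamma$. It gives
\[
 \frac{I_H}{nH}\le n^{2\eps}\Big(n^{1/\ell-t-\sigma}+n^{t+\sigma-(\gamma-1)/\ell}\Big).
\]
The first exponent in parentheses is at most $-\sigma$. So is the second, provided that $\ell(t+2\sigma)\le\gamma-1$. Now $\ell(t+2\sigma)\le f(t):=(1+1/t)(t+2\sigma)$. The function $f$ is convex, and
\[
 f(1)=2+4\sigma\le\gamma-1,\qquad
 f(t_0)=1+\kappa+\tfrac67(\gamma-3)\le\gamma-1.
\]
This proves~\eqref{eq:saving}.

Let $k=\lceil4n^{3\eps}\rceil$ and $n^\kappa\le K\le n$. Then $K\ge8k$, and the window $W$ of Lemma~\ref{lem:amplify} has
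\[
 \rho=\frac{nW}{p}=\frac{32k}{K}=O(n^{3\eps}/K).
\]
In particular $\rho=O(n^{3\eps-\sigma})$, because $\kappa>\sigma$. Lemma~\ref{lem:local} and~\eqref{eq:saving} give, for every $x\in Z$,
\[
 \E\big[N_\theta(x)\one\{N_\theta(x)\ge k\}\big]
 =O(\rho\,n^{6\eps-\sigma})=O(n^{9\eps-\sigma}/K).
\]
By Lemma~\ref{lem:amplify},
\[
 \Pr[M_\theta(Z)\ge K]=O\big(n^{1-\sigma+10\eps}K^{-3}\big)=O\big(n^{3\kappa+10\eps}K^{-3}\big).
\]
Summing over $K\ge n^\kappa$ gives $\E M_\theta(Z)=O(n^{\kappa+10\eps})$. The discarded keys add $O(n^\kappa\log n)$. Since $\eps>0$ can be arbitrarily small, the bound on $\E M_\theta(X)$ follows. Lemma~\ref{lem:model} transfers it to the maximum load.
\end{proof}

\section{Upper Bounds for Real and Multiply-Shift Hashing}\label{sec:real}

Let $X\subseteq\{0,\dots,u-1\}$ be a set of $n$ integers. For real $\alpha$, let $\cM(\alpha)$ be the largest number of keys $x$ for which $\alpha x\bmod1$ lies in one closed arc of length $1/n$. Put $\overline\cM=\int_0^1\cM(\alpha)\,d\alpha$.

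Changing $\alpha$ by at most $1/(nu)$ moves the keys by at most $1/n$ relative to one another. Hence
\begin{equation}\label{eq:stable}
 |\alpha-\alpha'|\le\frac1{nu}\quad\Longrightarrow\quad\cM(\alpha)\le2\cM(\alpha').
\end{equation}
For a prime $p\ge u$, the definitions also give
\begin{equation}\label{eq:grid}
 M_\theta(X)\le\cM(\theta/p)\le2M_\theta(X).
\end{equation}

\begin{theorem}[Real multipliers]\label{thm:real}
Every set of $n$ integers has $\overline\cM\le n^{2/7+o(1)}$, uniformly in $u$. In particular, some dilate has at most $n^{2/7+o(1)}$ points in every arc of length $1/n$.
\end{theorem}

\begin{proof}
Translating $X$ does not change $\cM$, so we may assume that $X\subseteq\{0,\dots,u-1\}$. Fix $\gamma\ge3$ and choose a prime $p\ge\max\{nu,n^\gamma\}$. By~\eqref{eq:stable} and~\eqref{eq:grid},
\[
 \overline\cM\le\frac2p\sum_{\theta=0}^{p-1}\cM(\theta/p)\le4\big(1+\E M_\theta(X)\big).
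\]
Apply Theorem~\ref{thm:main}, and let $\gamma\to\infty$.
\end{proof}

For powers of two $q>m$, \emph{multiply-shift} hashing~\cite{DHKP} chooses a uniform odd $a<q$ and sends $x$ to $\lfloor(ax\bmod q)\,m/q\rfloor$.

\begin{corollary}\label{cor:models}
For every set of $n$ keys in $\{0,\dots,u-1\}$, the expected maximum load is at most $n^{2/7+o(1)}$ in each of the following cases:
\begin{enumerate}
\item[(i)] linear hashing with a prime $p\ge nu$;
\item[(ii)] multiply-shift hashing with $q\ge nu$;
\item[(iii)] linear hashing with a uniformly random prime $p\in[P,2P]$, where $P>\max\{u,m\}$.
\end{enumerate}
In cases (i) and (ii) the expected maximum load is $O(\overline\cM)$.
\end{corollary}

\begin{proof}
Let $\mathcal A\subseteq\mathbb R/\Z$ be $\Delta$-separated. Averaging~\eqref{eq:stable} over disjoint arcs of length $\min\{\Delta,1/(nu)\}$ gives
\begin{equation}\label{eq:sample}
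 \sum_{\alpha\in\mathcal A}\cM(\alpha)\le2\max\{\Delta^{-1},nu\}\,\overline\cM.
\end{equation}
For (i), take $\mathcal A=\{\theta/p:0<\theta<p\}$, and use~\eqref{eq:grid} and Lemma~\ref{lem:model}. For (ii), take $\mathcal A=\{a/q:a\text{ odd}\}$. Each bucket corresponds to an arc of length $1/m$, so its load is $O(\cM(a/q))$. In both cases the expected maximum load is $O(\overline\cM)$, and Theorem~\ref{thm:real} applies.

For (iii), fix $\gamma\ge3$. If $P\ge n^\gamma$, apply Theorem~\ref{thm:main} to each prime. Otherwise let $\mathcal A$ consist of all $\theta/p$ with $p\in[P,2P]$ prime and $0<\theta<p$. This set is $1/(4P^2)$-separated, and $nu\le P^2$. There are $\Omega(P/\log P)$ primes in the range, so~\eqref{eq:sample} bounds the expected maximum load by $O(\overline\cM\log P)=O(\gamma\,\overline\cM\log n)$. Finally let $\gamma\to\infty$.
\end{proof}

\section{A Barrier to Polynomial Lower Bounds}\label{sec:barrier}

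We use Montgomery's conjecture~\cite[p.~142]{Mon} in mean-square form. This form follows from the one in~\cite[Conjecture~1.5]{GM} by grouping the points $t$ according to the size of the polynomial, in multiplicative steps of $N^\eps$.

\begin{conjecture}[Montgomery]\label{conj:M}
Fix $\eps>0$. If $N\le T$, $|b_k|\le1$, and $\mathcal T\subseteq[0,T]$ is $1$-separated, then
\[
 \sum_{t\in\mathcal T}\Big|\sum_{N<k\le2N}b_kk^{it}\Big|^2=O\big(T^\eps N(N+|\mathcal T|)\big).
\]
\end{conjecture}

By its \emph{character analogue} we mean the following hypothesis. For fixed $\eps>0$, all $N\le q$, all $|b_k|\le1$, and every set $\mathcal C$ of Dirichlet characters modulo $q$,
\[
 \sum_{\chi\in\mathcal C}\Big|\sum_{k\le N}b_k\chi(k)\Big|^2=O\big(q^\eps N(N+|\mathcal C|)\big).
\]

\begin{theorem}\label{thm:barrier}
Fix $\eps>0$.
\begin{enumerate}
\item[(i)] Conjecture~\ref{conj:M} implies that $\overline\cM=O(u^\eps)$ for every set of $n$ keys in $\{0,\dots,u-1\}$. The same bound then holds in cases (i) and (ii) of Corollary~\ref{cor:models}.
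\item[(ii)] The character analogue implies that $\E_{a,b}[\ML(h_{a,b},X)]=O(p^\eps)$ for every prime $p$ and every set $X\subseteq\F_p$ of $n$ keys.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $e(z)=e^{2\pi iz}$ and $B=\lfloor n/10\rfloor$. In both parts we split the sum into blocks of $B$ terms. Each block represents one multiplier and is large at the keys in its fullest arc.

(i) Put $R=10un$, $N=RB$ and $T=13Nu$. For $0\le r<R$, let
\[
 k_r=N+rB,\qquad \alpha_r=\frac{2N}{k_r}=\frac{2R}{R+r}.
\]
These points divide $(1,2]$ into intervals of length at most $2/R$. So~\eqref{eq:stable} gives $\overline\cM\le\frac4R\sum_r\cM(\alpha_r)$.

Let $y_r$ be the center of an arc attaining $\cM(\alpha_r)$, and let $\xi_r$ be independent random signs. Define
\[
 b_{k_r+v}=\xi_r\,e(-vy_r)\quad(1\le v\le B),\qquad
 \mathcal T=\{4\pi Nx+s:\ x\in X,\ s\in\Z,\ 0\le s\le R/10\}.
\]
The set $\mathcal T$ is $1$-separated, lies in $[0,T]$, and has $O(N)$ elements. For $t=4\pi Nx+s$ and $1\le v\le B$,
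\[
 \big|t\log(1+v/k_r)-2\pi\alpha_rxv\big|\le\frac{sB}{N}+\frac{TB^2}{2N^2}\le\frac15 .
\]
Suppose that $\alpha_rx$ lies in the chosen arc. Then $2\pi v(\alpha_rx-y_r)$ is within $\pi/10$ of $2\pi\Z$. So all terms $b_kk^{it}$ of the $r$-th block have argument within $1/5+\pi/10<\pi/3$ of that of $\xi_rk_r^{it}$. The block sum therefore has modulus at least $B/2$.

Averaging over the signs removes the cross terms between blocks, and leaves
\[
 \E_\xi\sum_{t\in\mathcal T}\Big|\sum_kb_kk^{it}\Big|^2
 \ge\frac R{10}\cdot\frac{B^2}4\sum_r\cM(\alpha_r)\ge\frac{N^2}{160}\,\overline\cM.
\]
The conjecture, applied with $\eps/4$, bounds the left side by $O(T^{\eps/4}N^2)$. Since $T=O(u^4)$, part (i) follows.

(ii) Take $q=p^2$ and $N=pB$. Each character $\chi$ modulo $p^2$ satisfies $\chi(1+pv)=e(x_\chi v/p)$ for a unique $x_\chi\in\F_p$. Each residue arises from exactly $p-1$ characters. Let $\mathcal C=\{\chi:x_\chi\in X\}$, so that $|\mathcal C|=O(N)$.

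For $1\le r<p$ and $\theta=r^{-1}\bmod p$ we have
\[
 \chi(r+pv)=\chi(r)\,e(\theta x_\chi v/p).
\]
Let $y_r$ be the center of an arc attaining $\cM(\theta/p)$. Put $b_{r+pv}=\xi_r\,e(-vy_r)$ for $0\le v<B$, and $b_k=0$ when $p\mid k$. As before, the $r$-th block has modulus at least $B/2$ whenever $\theta x_\chi/p$ lies in that arc. By~\eqref{eq:grid},
\[
 \E_\xi\sum_{\chi\in\mathcal C}\Big|\sum_kb_k\chi(k)\Big|^2
 \ge(p-1)\frac{B^2}4\sum_{\theta\ne0}M_\theta(X)=\Omega(N^2)\,\E M_\theta(X).
\]
The hypothesis with $\eps/2$, together with Lemma~\ref{lem:model}, completes the proof.
\end{proof}

\section{Discussion and Open Problems}\label{sec:discussion}

For real multipliers, random primes and primes of super-polynomial size, the worst-case expected maximum load now lies between
\[
 n^{\Omega(1/\log\log n)}\qquad\text{and}\qquad n^{2/7+o(1)}.
\]
Theorem~\ref{thm:barrier} suggests that the polynomial exponent of the lower bound is the right one. An unconditional proof would imply the Kakeya conjecture for upper Minkowski dimension~\cite{Zam,BCKKW}.

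A nearer goal is to remove the restriction on the prime. Lemma~\ref{lem:prune} saves nothing once $H$ exceeds the load we are trying to rule out. Lemma~\ref{lem:walks} weakens once the fractions produced by the walks collide modulo $p$. For $p$ near $n^2$, there are values of $H$ at which both problems occur.

\begin{openproblem}
Is there a constant $c>0$ such that the expected maximum load is $O(n^{1/3-c})$ for all key sets and all primes $n^{5/3}\le p\le n^3$? Is the same true of multiply-shift hashing when the keys may use all the bits of the word?
\end{openproblem}

The conditional bounds above say nothing about the exact sub-polynomial order of growth.

\begin{openproblem}
Can the constant $(\log2)/3$ in~\eqref{eq:lower} be increased? Can it be replaced by a function that tends to infinity?
\end{openproblem}

\end{document}
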